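\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\pagestyle{plain}
\title{Every Finite Group is the Local Fundamental Group of an Isolated Terminal Singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the classifying space of any complex reductive group is approximated, through any range of dimensions, by the link of an isolated terminal singularity. Together with Braun's finiteness theorem, this determines the fundamental groups of links of isolated log terminal singularities: they are exactly the finite groups. In characteristic $p$, we show that the local fundamental groups of isolated strongly $F$-regular singularities are exactly the finite groups of order prime to $p$.
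\end{abstract}
\maketitle

\section{Statements of Results}

We work over $\C$ except in \S 4. Singularities have dimension at least two. The \emph{link} of a point $o\in Z\subset\C^n$ is the intersection of $Z$ with a small sphere centered at $o$. Reductive groups need not be connected.

\begin{thm}\label{thm:main}
Let $G$ be a reductive algebraic group and let $r\ge 2$ be an integer. There are a normal affine $G$-variety $X$ and a point $o$ of the GIT quotient $Z=X\git G$ with the following properties.
\begin{enumerate}
\item $Z\setminus\{o\}$ is smooth, and $X\to Z$ is a principal $G$-bundle over it.
\item $2K_Z$ is Cartier, and $K_Z$ is Cartier if $G$ is finite or connected. Every divisor over $Z$ with center $o$ has log discrepancy at least $r$. In particular, $Z$ is terminal.
\item If $L$ is the link of $o\in Z$, the classifying map $L\to BG$ of the bundle in {\rm (1)} is an isomorphism on $\pi_i$ for all $i\le r$.
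\end{enumerate}
\end{thm}

The case of a finite group gives a complete list of local fundamental groups.

\begin{thm}\label{thm:finite}
For a group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is finite.
\item $G$ is the fundamental group of the link of an isolated Gorenstein terminal singularity.
\item $G$ is the fundamental group of the link of a Kawamata log terminal (klt) singularity.
\end{enumerate}
If $G$ has order $N\ge2$, the singularity in {\rm (2)} can be taken of dimension less than $N^3$.
\end{thm}

Kapovich and Koll\'ar proved that every finitely presented group is the fundamental group of the link of an isolated singularity. They also proved that every $\Q$-superperfect group, and so every finite group, occurs for a rational singularity (\cite{KK}, \cite{Ko}). For klt singularities, Koll\'ar conjectured that the group is finite. Xu \cite{Xu} proved this for its profinite completion, and Braun \cite{Br} proved it in full. This is the implication (3)$\Rightarrow$(1). To our knowledge, the converse question of which finite groups occur for isolated klt singularities has remained open. In a fixed dimension the groups obey a Jordan theorem \cite{BFMS}, so the dimension cannot be bounded independently of $G$.

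The two classical constructions do not answer the question. Every finite group is the fundamental group of the smooth locus of a linear quotient $\C^n/G$. But the isolated quotient singularities yield only groups acting freely on spheres, and all abelian subgroups of these are cyclic \cite{Wo}. The Godeaux--Serre construction \cite{Se} removes the points with nontrivial stabilizer by imposing invariant equations of large degree. The resulting cones are not log canonical.

Our proof starts from the Godeaux--Serre construction, applied to a reductive group as in \cite{To}. We choose the representation so that all fixed spaces have slightly less than half its dimension, and we use inhomogeneous equations. Their quadratic terms control the discrepancies, while their higher terms isolate the singularity. The quadrics are the entries of a product of two matrices. The real log canonical threshold of that ideal was computed in \cite{AW}; we need only a lower bound over $\C$, which we prove directly. It is known that a reductive quotient of a klt singularity is of klt type \cite{BGLM}. We need a quantitative estimate, and we prove that directly as well. The results in positive characteristic are in \S 4.

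\section{Proof of Theorem \ref{thm:main}}

\subsection*{The representation}
We need a representation $W$ of $G$, of some dimension $w\ge1$, such that
\begin{equation}\label{eq:W}
\dim W^g\le \frac{w-1}{2}\quad\text{for every semisimple } g\ne1 \text{ in } G.
\end{equation}
Embed $G$ in $\GL_n$ and take $W=\bigoplus_{j=1}^n\Lambda^j\C^n$, so that $w=2^n-1$. If $g$ has eigenvalues $\zeta_1,\dots,\zeta_n$ with $\zeta_1\ne1$, then $\dim W^g$ is the number of nonempty subsets $I\subset\{1,\dots,n\}$ with $\prod_{i\in I}\zeta_i=1$. Of two subsets differing only in the index $1$, at most one has product $1$. Since the empty set has product $1$, we get $\dim W^g\le 2^{n-1}-1$, which is \eqref{eq:W}.

Fix an integer $k\ge r+w^2+\dim G+2$, and put
\[
V=\Hom(\C^k,W)\oplus\Hom(W,\C^k),
\]
\[
c=k(w-1)+1,\qquad \lambda=kw-\frac{w(w-1)}2 .
\]
The representation $V$ is self-dual, has dimension $2kw$, and has trivial determinant. We have
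\begin{equation}\label{eq:numbers}
\dim V^g\le c-1 \ \text{ for semisimple } g\ne 1,\qquad
\lambda-c=k-1-\frac{w(w-1)}2\ge r.
\end{equation}

Let $\pi:V\to Y=V\git G$ be the quotient map. Let $o=\pi(0)$, and let $\cN=\pi^{-1}(o)$ be the null cone. Write points of $V$ as pairs $(A,B)$. The entries of the $k\times k$ matrix $BA$ are invariant quadrics. Choose a finite-dimensional space $\Sigma\subset\C[V]^G$ which is spanned by homogeneous invariants of positive degree, contains these entries, and generates $\C[V]^G$. It embeds $Y$ in $\Sigma^*$, with $o$ as the origin. The base locus of $\Sigma$ on $V$ is $\cN$.

Let $F_1,\dots,F_\lambda$ be general elements of $\Sigma$, and let $D_i=\{F_i=0\}\subset V$. The first $c$ of them will define $X$. The others will be used to estimate discrepancies.

\subsection*{A log canonical pair}
We claim that $(V,D_1+\dots+D_\lambda)$ is log canonical in a neighborhood of $\cN$. We use the semicontinuity of the log canonical threshold \cite{Mu}: in an algebraic family of nonzero polynomials $f_s$ on $V$, the set of $s$ for which $(V,\operatorname{div}f_s)$ is log canonical at $0$ is open.

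Index a basis of $W$ by $0,\dots,w-1$. Consider the $\lambda$ quadrics
\[
q_{i,a}=(BA)_{i,i+a}=\sum_{b=0}^{w-1}B_{i,b}\,A_{b,i+a},\qquad 0\le a\le w-1,\quad 1\le i\le k-a .
\]
Give $B_{i,b}$ the weight $b^2+2bi$ and $A_{b,j}$ the weight $-2bj$. The $b$-th term of $q_{i,a}$ has weight $(b-a)^2-a^2$, so its unique term of least weight is $B_{i,a}A_{a,i+a}$. No variable occurs in two of these $\lambda$ monomials. Hence $q=\prod q_{i,a}$ has a unique term of least weight, the squarefree monomial
\begin{equation}\label{eq:monomial}
\mu=\prod_{i,a}B_{i,a}\,A_{a,i+a}.
\end{equation}
The weights define a linear $\C^*$-action on $V$ which degenerates $\operatorname{div}q$ to the normal crossing divisor $\operatorname{div}\mu$. By semicontinuity, $(V,\operatorname{div}q)$ is log canonical at $0$.

Now $(q_{i,a})$ is a point of $\Sigma^\lambda$. A second application of semicontinuity shows that $(V,\sum D_i)$ is log canonical at $0$. Its non-log-canonical locus is closed and $G$-invariant, and the orbit closure of every point of $\cN$ contains $0$. The claim follows.

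Each $D_i$ contains $\cN$. Blowing up the generic point of a component of $\cN$ of codimension $m$ therefore gives a divisor of log discrepancy at most $m-\lambda$. Thus
\[
\codim_V\cN\ge\lambda\ge c+2.
\]
For $i\le c$, put $X_i=D_1\cap\dots\cap D_i$. By Bertini's theorem, $X_i\setminus\cN$ is smooth of codimension $i$. So $X_i$ is a complete intersection which is smooth in codimension one, and hence it is normal. Apply adjunction \cite[Proposition 5.46]{KM} successively to the normal Cartier divisors $X_i\subset X_{i-1}$, where $X_0=V$. Let $X$ be the connected component of $X_c$ containing the cone $\cN$. It is a normal $G$-variety, and we have shown that
\begin{equation}\label{eq:lc}
\bigl(X,\ \operatorname{div}(F_{c+1}\cdots F_\lambda)\bigr)\ \text{ is log canonical near } \cN .
\end{equation}
The normal variety $Z=X\git G$ is the connected component through $o$ of $Y\cap\Lambda$, where $\Lambda\subset\Sigma^*$ is the general linear subspace $\{F_1=\dots=F_c=0\}$.

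\subsection*{Proof of (1)}
Let $Y'\subset Y$ consist of $o$ and of all points whose closed orbit has a nontrivial stabilizer. By Luna's slice theorem \cite{Lu}, $Y'$ is closed and $\pi$ is a principal $G$-bundle over $Y^\circ=Y\setminus Y'$. Also by \cite{Lu}, the stabilizers of points with closed orbit are reductive and form finitely many conjugacy classes.

A nontrivial reductive group contains a semisimple element other than $1$. So there are finitely many semisimple elements $g_j\ne1$ such that every closed orbit with nontrivial stabilizer meets some $V^{g_j}$. By \eqref{eq:numbers}, $\dim Y'\le c-1$. Hence $\Lambda\cap Y'=\{o\}$, and
\[
X^\circ=X\setminus\cN\longrightarrow Z^\circ=Z\setminus\{o\}
\]
is a principal $G$-bundle. As $X^\circ$ is smooth, so is $Z^\circ$. The dimension of $Z$ is
\[
d=2kw-c-\dim G=k(w+1)-1-\dim G\ge r+2 .
\]

\subsection*{Proof of (2)}
Let $\Omega$ be the residue on $X$ of the standard volume form of $V$ with respect to $F_1,\dots,F_c$. It is a $G$-invariant generator of $\omega_X$. Let $\xi$ be a generator of the top exterior power of the Lie algebra of $G$. On $X^\circ$, the contraction $\iota_\xi\Omega$ is a nowhere vanishing section of $\pi^*\omega_{Z^\circ}$. The group acts on it through the character $\det\operatorname{Ad}$. This character has order at most two, and it is trivial if $G$ is finite or connected. So $(\iota_\xi\Omega)^{\otimes2}$ descends to a generator $\eta$ of $\omega_{Z^\circ}^{\otimes2}$, and $\iota_\xi\Omega$ itself descends if $G$ is finite or connected. This proves the assertions about $K_Z$.

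Let $E$ be a prime divisor on a smooth birational model of $Z$, with center $o$. Let $\alpha$ be its log discrepancy, so that $\ord_E\eta=2(\alpha-1)$. We first lift $E$ to $X$ after a finite extension.

Let $R$ be the discrete valuation ring of $E$. The morphism
\[
X\times_Z\Spec R\longrightarrow\Spec R
\]
is a good quotient by $G$, so it sends invariant closed sets to closed sets. The closure of its generic fiber is therefore surjective, and also flat, over $\Spec R$. A faithfully flat morphism of finite presentation to an affine scheme acquires a section after a quasi-finite faithfully flat base change \cite[17.16.2]{EGA}. Normalizing and spreading out, we obtain:
\begin{itemize}
\item a smooth variety $Z'$, generically finite over our model of $Z$;
\item a prime divisor $E'\subset Z'$ dominating $E$, with some ramification index $e$;
\item a morphism $s:Z'\to X$ over $Z$.
\end{itemize}
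The pullback $\eta'$ of $\eta$ to $Z'$ has order $2(e\alpha-1)$ along $E'$.

Let $G^0$ be the identity component of $G$, with an invariant volume form $dg$. By (1), the morphism
\[
\Phi:Z'\times G^0\to X,\qquad (z,g)\mapsto g\cdot s(z),
\]
is dominant and generically finite. Up to a nonzero constant,
\[
\Phi^*\Omega^{\otimes2}=\eta'\otimes(dg)^{\otimes2}.
\]
Indeed, both sides are $G^0$-invariant, and they agree along $Z'\times\{1\}$ by the definition of $\eta$. So $\Phi^*\Omega$ has order $e\alpha-1$ along the divisor $P=E'\times G^0$.

We have $\Phi(P)\subset\cN$. By \eqref{eq:lc}, the form $\Omega/(F_{c+1}\cdots F_\lambda)$ has at most a simple pole along each divisor over $X$ with center in $\cN$. This property is preserved by generically finite pullback. Each $F_j$ is a function on $Z$ vanishing at $o$, so it has order at least $e$ along $P$. Consequently
\[
e\alpha=\ord_P\Phi^*\Omega+1\ \ge\ \sum_{j=c+1}^{\lambda}\ord_P\Phi^*F_j\ \ge\ (\lambda-c)\,e .
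\]
Thus $\alpha\ge\lambda-c\ge r$.

\subsection*{Proof of (3)}
We first estimate the codimension of $V'=\pi^{-1}(Y')$. A nonzero point of $V'$ with closed orbit lies in some $G\cdot V^{g_j}$. If the orbit of $x$ is not closed, the Hilbert--Mumford criterion gives a nontrivial one-parameter subgroup $\gamma$ such that $x$ lies in the sum $V^{\gamma\ge0}$ of the weight spaces of nonnegative weight. Since $V$ is self-dual,
\[
\codim V^{\gamma\ge0}=\tfrac12\bigl(\dim V-\dim V^\gamma\bigr)\ge\tfrac12k(w+1)\ge k .
\]
Conjugating $\gamma$ into a fixed maximal torus, we see that there are finitely many such subspaces up to $G$. Hence $\codim V'\ge k-\dim G$, and $V\setminus V'$ is $r$-connected. This space is the homotopy fiber of the classifying map $Y^\circ\to BG$. So that map is an isomorphism on $\pi_i$ for $i\le r$.

Choose a Hermitian metric on $\Sigma^*$ for which the graded pieces are orthogonal. Let $S_\epsilon$ be the sphere of radius $\epsilon$. The positive scalars act on $Y^\circ$ through $V$, and each of their orbits meets $S_\epsilon$ exactly once. So $S_\epsilon\cap Y^\circ$ is a deformation retract of $Y^\circ$.

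We now use the local Lefschetz theorem of Goresky and MacPherson \cite[Part II, \S1.3]{GM}, in the following form. Let $U$ be a smooth, connected, locally closed subvariety of dimension $m$ in a vector space. Let $\Lambda$ be a general linear subspace of codimension $c$ through the origin. Then, for small $\epsilon$, the pair $(S_\epsilon\cap U,\ S_\epsilon\cap U\cap\Lambda)$ is $(m-c-1)$-connected.

Take $U=Y^\circ$. Since $\Lambda\cap Y'=\{o\}$, the smaller space is the whole link $L$. Therefore $L\to Y^\circ$ is an isomorphism on $\pi_i$ for $i\le d-2$, and $d-2\ge r$. This proves (3), and with it Theorem \ref{thm:main}. \qed

\medskip

Connected groups give examples with simply connected links.

\begin{cor}
For every finite abelian group $T$, there is an isolated Gorenstein terminal singularity whose link $L$ satisfies
\[
\pi_1(L)=1,\qquad H^2(L,\Z)=0,\qquad H^3(L,\Z)\cong T .
\]
\end{cor}

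\begin{proof}
Write $T=\prod\Z/n_i$, and take $G=\prod\PGL_{n_i}$ and $r=4$. The space $BG$ has the stated invariants, and so $L$ has them too. Terminal singularities over $\C$ are Cohen--Macaulay, so $Z$ is Gorenstein.
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}

The implication (2)$\Rightarrow$(3) is clear. Braun \cite{Br} proves that the smooth locus of a small conical neighborhood of a klt point has finite fundamental group. By normality, this group surjects onto the fundamental group of the link. This gives (3)$\Rightarrow$(1).

The implication (1)$\Rightarrow$(2) is Theorem \ref{thm:main} for a finite group. To bound the dimension, we repeat the construction with smaller parameters. In this case Hamm's connectivity theorem can replace the local Lefschetz theorem.

Let $G$ have order $N\ge2$. Let $W$ be the regular representation with its trivial summand removed, so that $w=N-1$. An element of order $m\ge2$ has a fixed space of dimension $N/m-1$, so \eqref{eq:W} holds. Take
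\[
k=3+\frac{w(w-1)}2 .
\]
Then $k\ge w$, $\lambda-c=2$ and $d=kN-1\ge5$. These inequalities suffice for the construction of $X$ and for the proofs of (1) and (2) in \S2. So $Z=X/G$ has an isolated terminal singularity at $o$, with $K_Z$ Cartier. It is Gorenstein, and its dimension $d$ is less than $N^3$.

Here $\cN=\{0\}$, so $(X,0)$ is an isolated complete intersection singularity of dimension $d$. By Hamm's theorem \cite{Ha}, its link is $(d-2)$-connected. Form this link with a $G$-invariant metric. Then $G$ acts freely on it, and the quotient is homotopy equivalent to the link of $o\in Z$. The fundamental group of the latter is therefore $G$. \qed

\section{Local Fundamental Groups in Positive Characteristic}

Let $\Bbbk$ be an algebraically closed field of characteristic $p>0$. In this section, the local fundamental group of a singularity is the \'etale fundamental group of the punctured spectrum of its strict henselization. For a strongly $F$-regular singularity, Carvajal-Rojas, Schwede and Tucker \cite{CST} proved that this group is finite of order prime to $p$. The construction of \S2 gives the converse in every characteristic.

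\begin{thm}\label{thm:p}
Let $G$ be a finite group.
\begin{enumerate}
\item $G$ is the local fundamental group of an isolated strongly $F$-regular singularity over $\Bbbk$ if and only if $p$ does not divide $|G|$.
\item If $p$ is odd or $|G|$ is odd, then $G$ is the local fundamental group of an isolated terminal singularity over $\Bbbk$ with Cartier canonical divisor.
\end{enumerate}
\end{thm}

\begin{proof}
The ``only if'' part of (1) is \cite{CST}. For the rest, we may assume that $N=|G|\ge2$ and that $p$ and $N$ are not both even.

\emph{The construction.} Let $I\subset\Bbbk[G]$ be the augmentation ideal, and put $W=I\oplus\Bbbk[G]$. Then $w=2N-1$. Let $g\in G$ have prime order $\ell$. If $\ell\ne p$, its fixed spaces in $W$ and $W^*$ have dimension $2N/\ell-1$. If $\ell=p$, then $p\ge3$, and $g$ has at most $2N/p$ Jordan blocks on each of $W$ and $W^*$. In both cases the fixed spaces have dimension at most $N-1=(w-1)/2$.

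Define $V$, $c$, $\lambda$ and $Y$ as in \S2, with $k\ge w$ so large that $\lambda-c\ge N+1$. Then $\dim V^g\le c-1$ for all $g\ne1$. Choose $\Sigma$ as before, and require it to contain algebra generators $y_i$ together with all products $y_iy_j$. Then $\Sigma$ defines an immersion of $Y\setminus\{o\}$ into a projective space $\mathbb P$. For general $F_1,\dots,F_\lambda\in\Sigma$, the following hold.
\begin{itemize}
\item[(a)] For each $g\ne1$, the linear space $\{F_1=\dots=F_c=0\}\subset\mathbb P$ misses the closure of the image of $V^g\setminus\{0\}$. This follows from $\dim V^g\le c-1$.
\item[(b)] The scheme $\{F_1=\dots=F_c=0\}\subset V$ is smooth of codimension $c$ away from $0$. This follows from (a) and Bertini's theorem, since the locus where $G$ acts freely is unramified over $\mathbb P$.
\item[(c)] $(F_1\cdots F_\lambda)^{p-1}\notin\fm^{[p]}$, where $\fm$ is the ideal of $0\in V$. Indeed, let $\mu$ be the squarefree monomial \eqref{eq:monomial}. The coefficient of $\mu^{p-1}$ in $(F_1\cdots F_\lambda)^{p-1}$ is a polynomial function on $\Sigma^\lambda$, and it takes the value $1$ at $(q_{i,a})$.
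\end{itemize}
Let $X$ be the connected component through $0$ of the scheme in (b), and let $Z=X/G$. Then $X$ is normal, $G$ acts freely on $X\setminus\{0\}$, and $Z$ is smooth away from the image $o$ of $0$. The ring $R=\cO_{X,0}$ is a complete intersection of dimension at least three. By Grothendieck's purity theorem \cite[X, 3.4]{SGA2}, its local fundamental group is trivial. So the local fundamental group of $(Z,o)$ is $G$.

\emph{Strong $F$-regularity.} Put $h=F_{c+1}\cdots F_\lambda$. By (c) and Fedder's criterion \cite{Fe}, the $R$-linear map $R\to R^{1/p}$ sending $1$ to $h^{(p-1)/p}$ splits. The ring $R_h$ is regular, so $R$ is strongly $F$-regular \cite[Theorem 3.3]{HH}. If $p\nmid N$, then $\cO_{Z,o}=R^G$ is a direct summand of $R$, and so it is strongly $F$-regular too \cite[Theorem 3.1]{HH}. This proves (1).

\emph{Discrepancies.} The same splitting shows that $(X,\operatorname{div}h)$ is $F$-pure at $0$. It is therefore log canonical there \cite[Theorem 3.3]{HW}. The residue form $\Omega$ descends to a generator $\omega$ of the canonical sheaf of $Z$, so $K_Z$ is Cartier.

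Let $E$ be a prime divisor on a normal birational model of $Z$, with center $o$. Let $P$ be a divisor above $E$ on the normalization of that model in $\Bbbk(X)$. Write $u=\ord_P$. Let $e$ be the ramification index, let $\delta$ be the exponent of the different, and put $b=\min_{\varphi\in\Sigma}u(\varphi)\ge1$. The ramification formula and log canonicity give
\begin{equation}\label{eq:wild}
e\ord_E\omega+\delta=\ord_P\Omega\ \ge\ u(h)-1\ \ge\ (\lambda-c)\,b-1 .
\end{equation}

It remains to bound $\delta$. For $g\ne1$, let $t_g$ be the minimum of $u(z-z\circ g)$ over all linear forms $z$ on $V$. The forms $z-z\circ g$ are exactly the linear forms vanishing on $V^g$. We claim that $t_g\le b$.

Let $x$ be the point of $X$ with values in the valuation ring of $u$. Let $x'$ be its image under a linear projection of $V$ onto $V^g$. All coordinates of $x-x'$ have valuation at least $t_g$. Suppose that $t_g>b$. Then $u(\varphi(x)-\varphi(x'))>b$ for all $\varphi\in\Sigma$. So $x'\ne0$, and the images of $x$ and $x'$ in $\mathbb P$ have the same specialization. This point lies on $\{F_1=\dots=F_c=0\}$ and in the closure of the image of $V^g\setminus\{0\}$. That contradicts (a), and the claim follows.

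A general linear form $z$ satisfies $u(z-z\circ g)=t_g$ for all $g\ne1$. It is integral over $\cO_Z$. Its conjugates are distinct, so it generates $\Bbbk(X)$ over $\Bbbk(Z)$. Hence the different divides $\prod_{g\ne1}(z-z\circ g)$, and $\delta\le(N-1)b$. Now \eqref{eq:wild} yields
\[
e\ord_E\omega\ \ge\ (\lambda-c-N+1)\,b-1\ \ge\ 2b-1>0 .
\]
Thus $Z$ is terminal, which proves (2).
\end{proof}

The equations $F_i$ are inhomogeneous, and the proofs depend on this. We do not know whether every finite group occurs for an isolated klt singularity with a good $\C^*$-action.

\end{document}
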